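\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MM}{\mathscr M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
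\newcommand{\sU}{\mathsf U}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\title{\textbf{K3 Surfaces of Genus 42 and Rational Curves\\ on the Quintic del Pezzo Threefold}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli space $\MM_{42}$ of primitively polarized K3 surfaces of genus $42$ (degree $82$) is unirational. The largest genus for which unirationality appears in the literature is $22$, and both $\MM_{41}$ and $\MM_{43}$ have nonnegative Kodaira dimension. More precisely, we show that the universal K3 surface of genus $42$ is birational to the moduli space of rational curves of degree $12$ on the quintic del Pezzo threefold. The curve attached to a pointed surface $(S,p)$ comes from the quiver representation formed by the fibers at $p$ of three spherical bundles of ranks $3$, $5$ and $2$. O'Grady's generalized Franchetta conjecture in genus $42$ follows.
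\end{abstract}

\section{Introduction and main results}

\subsection{Historical background}

Let $\MM_g$ be the $19$-dimensional moduli space of primitively polarized complex K3 surfaces $(S,h)$ with $h^2=2g-2$, and let $\MM_{g,1}$ be the universal K3 surface over it. It is a classical problem to decide for which $g$ the general such surface can be written down with free parameters, that is, for which $g$ the variety $\MM_g$ is unirational.

For $g\le5$, double planes and complete intersections give the answer. Mukai treated the genera $6\le g\le13$ and $g=16,18,20$, mostly by means of rigid and semi-rigid vector bundles \cite{Muk88,Muk92,Muk96,Muk06,Muk16}. Special cubic fourfolds were used by Nuer \cite{Nuer} and Farkas--Verra \cite{FV14} in genus $14$, and by Farkas--Verra \cite{FV22} in genus $22$; see \cite{Sta} for a survey. In genus $16$, Mukai regarded the homomorphisms between two stable bundles on $S$ as a family of representations of a Kronecker quiver. Meng has recently used this technique to settle the genera $21$ and $15$ \cite{Meng21,Meng15}. To our knowledge, no genus $g>22$ has been treated in the literature.

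In the opposite direction, Gritsenko, Hulek and Sankaran \cite{GHS} proved that $\MM_g$ is of general type for $g\ge63$, and that it has nonnegative Kodaira dimension whenever
\[
g\ge41,\qquad g\notin\{42,45,46,48\}.
\]
In this article we prove unirationality for the first of these four exceptional genera.

We also work with quiver representations formed by stable bundles. However, we do not describe $S$ as a zero locus in a quiver moduli space. We show instead that the representation at \emph{one} general point of $S$, together with a rational curve in its space of arrows, determines the whole surface, and that these data satisfy only conditions that can be solved rationally.

\subsection{Setup and statement of main results}

A general K3 surface $(S,h)$ of genus $42$ carries unique slope-stable bundles $A,B,E$ with Mukai vectors
\begin{equation}\label{eq:vectors}
v(A)=(3,h,14),\qquad v(B)=(5,2h,33),\qquad v(E)=(2,h,21).
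\end{equation}
All three are spherical. The spaces
\[
U=\Hom(A,B),\qquad V=\Hom(B,E),\qquad W=\Hom(A,E)
\]
have dimensions $5$, $7$ and $9$. Each point $p\in S$ gives a representation
\[
t_p:U\longrightarrow\Hom(A_p,B_p)
\]
of the $5$-Kronecker quiver, and hence a rational map
\[
\gamma_p:\PP(U)=\PP^4\dashrightarrow\Gr(3,B_p),\qquad[\varphi]\longmapsto\varphi(A_p).
\]
It is defined by ten cubic minors, whose zero scheme we denote by $C_p\subset\PP(U)$.

Let $Y\subset\PP^6$ be the quintic del Pezzo threefold, the smooth linear section of $\Gr(3,5)$ of codimension three. Its automorphism group is $\PGL_2$ \cite{MU,PV}. Let $\mathfrak R$ be the space of morphisms $\PP^1\to Y$ of degree $12$ under which the tautological subbundle and quotient bundle pull back to $\OO(-4)^{\oplus3}$ and $\OO(6)^{\oplus2}$. This is an irreducible variety (Proposition~\ref{prop:curves}). The group $\PGL_2\times\PGL_2$ acts on it through the source and the target, and we take the quotient in the birational sense.

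\begin{thm}\label{thm:main}
Let $(S,h)$ be a general primitively polarized K3 surface of genus $42$, and let $p\in S$ be a general point.
\begin{enumerate}[(i)]
\item The composition map $V\otimes U\to W$ determines a rational normal quartic curve $\Lambda\subset\PP(U)$.
\item The restriction of $\gamma_p$ to $\Lambda$ is a morphism of degree $12$. Its image spans a $\PP^6$, which cuts $\Gr(3,B_p)$ in a smooth quintic del Pezzo threefold.
\item The resulting map
\[
\MM_{42,1}\dashrightarrow\mathfrak R/(\PGL_2\times\PGL_2),\qquad(S,p)\longmapsto[\gamma_p|_\Lambda],
\]
is birational.
\end{enumerate}
In particular, $\MM_{42,1}$ and $\MM_{42}$ are unirational (Corollary~\ref{cor:unirational}), and the generalized Franchetta conjecture is true in genus $42$ (Corollary~\ref{cor:franchetta}).
\end{thm}

No second marked point can be added, since $\MM_{42,2}$ is not uniruled (Remark~\ref{rem:sharp}). The proof has two main steps.
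\begin{itemize}
\item The curve $\Lambda$ has to be found. It comes from a syzygy that no dimension count predicts.
\item The surface $S$ has to be recovered from the pair $(t_p,\Lambda)$. Both sides of (iii) have dimension $21$, so this reconstruction is also what yields dominance.
\end{itemize}
The first step rests on the following splitting statement.

\begin{proposition}[{= Propositions~\ref{prop:split}, \ref{prop:Lambda} and~\ref{prop:span}}]\label{prop:summary}
Assume that $\Pic(S)=\ZZ h$. The kernel of the map $W^*\otimes\OO(-1)\to V^*\otimes\OO$ on $\PP(U)$ induced by composition is $\OO(-4)\oplus\OO(-5)$. The nine cubics given by the first summand cut out a nondegenerate curve $\Lambda$ with Hilbert polynomial $4n+1$.
\end{proposition}

For the second step, we recover in turn the nine cubics, the composition map, the hypersurface $D=\bigcup_{q\in S}C_q$, and finally $S$. The required rank conditions all follow from slope-stability on $S$, and no computer calculation is used.

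\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the properties of $A$, $B$ and $E$ that we need. In Section~\ref{sec:loci} we study the hypersurface $D$ and its double surface, and prove the splitting. Section~\ref{sec:Lambda} is devoted to the curve $\Lambda$. The reconstruction is carried out in Section~\ref{sec:reconstruction}. In Section~\ref{sec:proof} we parametrize $\mathfrak R$ and prove Theorem~\ref{thm:main} and its corollaries.

We work over $\CC$, and projective spaces and bundles parametrize lines. In Sections~\ref{sec:prelim}--\ref{sec:reconstruction}, $S$ is a K3 surface with $\Pic(S)=\ZZ h$ and $h^2=82$.

\section{Preliminaries on spherical bundles}\label{sec:prelim}

\subsection{Stable sheaves}

A torsion-free sheaf $G$ of rank $r$ with $c_1(G)=dh$ has slope $\mu(G)=d/r$, and ``stable'' always means slope-stable. Its Mukai vector is $v(G)=(r,c_1,r+c_1^2/2-c_2)$. The Mukai pairing is $\langle(r,c,s),(r',c',s')\rangle=cc'-rs'-r's$, and $\chi(G,G')=-\langle v(G),v(G')\rangle$.

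Two fractions $a/b<c/d$ are \emph{adjacent} if $bc-ad=1$. Every fraction strictly between them then has denominator at least $b+d$. We use the following standard facts; see \cite{HL,Huy} for general background.
\begin{enumerate}[(S1)]
\item A stable sheaf $G$ satisfies $v(G)^2\ge-2$. Its double dual is stable, and
\[
v(G^{**})^2=v(G)^2-2r\length(G^{**}/G).
\]
\item If $v=(r,dh,s)$ satisfies $v^2=-2$ and $r>0$, there is a unique stable sheaf with Mukai vector $v$, and it is locally free \cite{Kul}.
\item Tensor products and symmetric powers of semistable bundles are semistable.
\item Let $P,Q$ be stable, with $P$ locally free, and suppose that $\operatorname{rk}(P)c_1(Q)-\operatorname{rk}(Q)c_1(P)=h$. Then every nonsplit extension of $Q$ by $P$ is stable \cite[Lemma~2.1]{Yos}. By (S1) and Serre duality, $\Ext^1(P,Q)=0$ if $(v(P)+v(Q))^2<-2$.
\end{enumerate}
We also use freely that a saturated subsheaf of a bundle on $S$ is locally free, and that an injective map between bundles of the same rank and determinant is an isomorphism.

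\subsection{The three bundles}

The vectors \eqref{eq:vectors} have square $-2$, so $A,B,E$ exist by (S2). Their slopes $\frac13<\frac25<\frac12$ are pairwise adjacent, and
\[
c_2(A)=30,\qquad c_2(B)=136.
\]
The pair $(A,E)$ is a member of Series~A in \cite{Meng15}, and the next proof is of the same kind as that of \cite[Proposition~2.4]{Meng15}.

\begin{lemma}\label{lem:homs}
The spaces $U,V,W$ have dimensions $5,7,9$. For every $p\in S$ and every nonzero $a\in A_p$, the map $W\to E_p$, $\theta\mapsto\theta(a)$, is surjective.
\end{lemma}

\begin{proof}
The three Euler characteristics are $5,7,9$. The groups $\Ext^2$ vanish by stability and the groups $\Ext^1$ by (S4). Let $Q$ be the kernel of $a:A^*\to k(p)$. Then $v(E^*)+v(Q)=(5,-2h,34)$ has square $-12$, so $\Ext^1(E^*,Q)=0$. Hence $\Hom(E^*,A^*)\to\Hom(E^*,k(p))$ is surjective.
\end{proof}

\begin{lemma}\label{lem:maps}
\begin{enumerate}[(i)]
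\item Every nonzero $\theta\in W$ has generic rank two and vanishes along no curve.
\item Every nonzero $\varphi\in U$ is injective. Its cokernel $F_\varphi$ is stable, and $\length(F_\varphi^{**}/F_\varphi)\le2$.
\item If this length is $2$, then $F_\varphi^{**}\simeq E$ and $\Hom(F_\varphi,E)=\CC$. Otherwise $\Hom(F_\varphi,E)=0$.
\item For every nonzero $a\in A_p$, the map $U\to B_p$, $\varphi\mapsto\varphi(a)$, has rank at least four.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The slope of the image lies in $[\frac13,\frac12]$, so the image does not have rank one. Moreover $\Hom(A(mh),E)=0$ for $m\ge1$.

(ii) The saturation of the image has rank at most $3$ and slope in $[\frac13,\frac25]$. It therefore has rank $3$ and slope $\frac13$, and it equals $A$. So $F_\varphi$ is torsion-free, with Mukai vector $(2,h,19)$ of square $6$. Its rank one quotients are quotients of $B$ and have slope at least $1$, so it is stable. The bound on the length is (S1).

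(iii) A nonzero map $F_\varphi\to E$ induces an isomorphism $F_\varphi^{**}\simeq E$. By (S2), such an isomorphism exists exactly when the length is $2$.

(iv) Let $\varphi_1,\varphi_2\in U$ be independent, and let $G$ be the cokernel of $(\varphi_1,\varphi_2):A\to B^{\oplus2}$. It suffices to show that $G$ is locally free. It is an extension of $F_{\varphi_1}$ by $B$, hence torsion-free, and $v(G)=(7,3h,52)$ has square $10$. A destabilizing quotient of $G$ has rank at most $6$ and slope in $[\frac25,\frac37]$, so it has rank $5$ and slope $\frac25$. The kernel of the map from $B^{\oplus2}$ onto this quotient is then $B\otimes\ell$ for a line $\ell\subset\CC^2$. This kernel contains $A$, contrary to the independence of $\varphi_1,\varphi_2$. So $G$ is stable, and it is locally free by (S1), because $10-14<-2$.
\end{proof}

\begin{lemma}\label{lem:K}
The evaluation map $W\otimes\OO_S\to A^*\otimes E$ is surjective outside a finite set. Its kernel $\cK$ is a stable bundle of rank $3$ with $c_1(\cK)=-h$. The fibers $\cK_p$ over any dense open subset of $S$ span $W$.
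\end{lemma}

\begin{proof}
The image is a globally generated subsheaf of a semistable bundle of rank $6$ and slope $\frac16$. It has nine independent sections, so it is not trivial and its first Chern class is positive. Hence it has rank $6$ and first Chern class $h$, which proves the first assertion. A saturated subsheaf of a trivial bundle with $c_1\ge0$ is trivial. Since $H^0(\cK)=0$, every nonzero subsheaf of $\cK$ has negative first Chern class, and $\cK$ is stable. If the fibers $\cK_p$ lay in a hyperplane of $W$, we would obtain a nonzero map $A^*\otimes E\to\OO_S$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:forms}
If $1\le k\le5$ and $m\le k/3$, then $H^0(S,(\Sym^kA^*)(mh))=0$.
\end{lemma}

\begin{proof}
By (S3) only the case $(k,m)=(3,1)$ needs an argument. Equip $A$ with its Hermite--Einstein connection \cite{Don}. The induced connection on $\Sym^3A^*\otimes\det A$ is Hermite--Einstein of degree zero, so every holomorphic section is parallel \cite[Chapter~III]{Kob}. The closure of the holonomy group of $A$ in $\mathrm U(3)$ is connected, because $S$ is simply connected, and it acts irreducibly, because $A$ is stable. It therefore contains a conjugate of $\mathrm{SO}(3)$, and this group fixes no nonzero cubic form.
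\end{proof}

\section{\texorpdfstring{Degeneracy loci in $\PP(U)$}{Degeneracy loci in P(U)}}\label{sec:loci}

\subsection{\texorpdfstring{The hypersurface $D$}{The hypersurface D}}

Let $\OO(-\xi)\subset A$ be the tautological line bundle on $\PP(A)$, and let $H$ be the hyperplane class of $\PP(U)$. We omit pullbacks from the notation. Let
\[
X=\{(p,[a],[\varphi]):\varphi(a)=0\}\subset\PP(A)\times\PP(U)
\]
be the zero scheme of the natural map $\OO(-\xi-H)\to B$. Denote its projections by
\[
\pi:X\to S,\qquad\nu:X\to\PP(U),
\]
and put $X_p=\pi^{-1}(p)$ and $D=\nu(X)$. As a set, $\nu(X_p)=C_p$.

\begin{proposition}\label{prop:X}
The scheme $X$ is isomorphic to an integral divisor of class $5\xi+2h$ in $\PP(A)$. On $X$ we have
\begin{equation}\label{eq:numbers}
H^3=12,\quad H^2\xi=-56,\quad H^2h=164,\quad H\xi h=-164,\quad Hh^2=820,\quad\xi h^2=410.
\end{equation}
In particular, $H$ and $\xi$ have degrees $10$ and $5$ on the general fiber of $\pi$.
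\end{proposition}

\begin{proof}
By Lemma~\ref{lem:maps}(iv), the map $U\otimes\OO(-\xi)\to B$ on $\PP(A)$ has corank at most one everywhere. So $X$ is isomorphic to the zero scheme of its determinant, a section of $\OO(5\xi+2h)$.

Suppose that the determinant is zero. The kernel and the cokernel are then line bundles, of classes $l_1$ and $l_2$, and $c(B)(1-\xi)^{-5}=(1+l_2)(1+l_1)^{-1}$. The terms of degrees one and two give
\[
-l_1(5\xi+2h)=15\xi^2+10h\xi+c_2(B).
\]
Writing $-l_1=\alpha\xi+\beta h$, we find $\alpha=3$ and $5\beta=4$, which is absurd. So $X$ is a divisor.

By Lemma~\ref{lem:forms}, a nonzero effective divisor of class $k\xi+mh$ with $k\le5$ has $m>k/3\ge0$. If $X$ were a sum of two such divisors, both would have $m=1$ and hence $k\le2$. This is impossible, so $X$ is integral.

On $\PP(A)$ we have $\xi^3+h\xi^2+c_2(A)\xi=0$. Hence $\xi^2h^2=82$, $\xi^3h=-82$, $\xi^4=52$, while $\xi^2c_2(B)=136$. With $c_2=c_2(B)$, the class of $X$ in $\PP(A)\times\PP(U)$ is
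\begin{align*}
c_5(B(\xi+H))={}&(5\xi+2h)H^4+(10\xi^2+8h\xi+c_2)H^3\\
&+(10\xi^3+12h\xi^2+3c_2\xi)H^2+(5\xi^4+8h\xi^3+3c_2\xi^2)H,
\end{align*}
and \eqref{eq:numbers} follows.
\end{proof}

Thus $D$ is an integral hypersurface whose degree divides $12$. The fiber $\nu^{-1}([\varphi])$ is $\operatorname{Proj}\Sym$ of the sheaf $\coker(\varphi^*)=\mathscr Ext^1(F_\varphi,\OO_S)$, which has the same length as $F_\varphi^{**}/F_\varphi$. By Lemma~\ref{lem:maps}(ii):
\begin{equation}\label{eq:fibers}
\text{every fiber of $\nu$ is a scheme of length $\le2$ or a line in some plane $\PP(A_p)$.}
\end{equation}
In particular, a point of $\PP(U)$ lies on $C_p$ for at most two points $p$.

\begin{lemma}\label{lem:Cp}
For all but finitely many $p$, the scheme $C_p$ is an arithmetically Cohen--Macaulay curve that lies on no quadric, and the minors give an isomorphism $\bw^3B_p^*\otimes\det A_p\simeq H^0(I_{C_p}(3))$. For general $p$, the fiber $X_p$ is a reduced plane quintic, and $\nu$ maps it isomorphically onto $C_p$.
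\end{lemma}

\begin{proof}
Since $X$ is an integral threefold, $X_p$ is a curve for all but finitely many $p$, and it is reduced for general $p$. When $X_p$ is a curve, $C_p$ has the expected codimension, and its ideal is resolved by the Eagon--Northcott complex \cite[Appendix~A2.6]{Eis}. This gives the first assertion. The lines in \eqref{eq:fibers} sweep out at most a surface, which does not dominate $S$. For general $p$, therefore, every nonzero $\varphi$ has rank at least $2$ at $p$, and then $X_p\simeq C_p$.
\end{proof}

\subsection{\texorpdfstring{The double surface $\Sigma$}{The double surface}}

Composition gives a map $V\otimes\OO\to W\otimes\OO(1)$ on $\PP(U)$, whose kernel at $[\varphi]$ is $\Hom(F_\varphi,E)$. We denote its transpose by $\rho$, and define $\cR$ and $\cL$ by the exact sequence
\begin{equation}\label{eq:RL}
0\longrightarrow\cR\longrightarrow W^*\otimes\OO(-1)\xrightarrow{\ \rho\ }V^*\otimes\OO\longrightarrow\cL\longrightarrow0.
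\end{equation}
Let $\Sigma$ be the scheme defined by the maximal minors of $\rho$. By Lemma~\ref{lem:maps}(iii), $\cL$ is a line bundle on $\Sigma$, the support of $\Sigma$ lies in $D$, and $\nu$ is an isomorphism over $D\setminus\Sigma$. The surjection $V^*\otimes\OO\to\cL$ defines a family of maps $\psi:B\to E$ with $\psi\varphi=0$. Put $M=\cL(-1)$.

\begin{lemma}\label{lem:M}
On $\Sigma$, the line bundles $\OO(1)$ and $\cL$ are numerically equivalent to $M^2$ and $M^3$. Consequently:
\begin{enumerate}[(i)]
\item The degree of a $k$-dimensional subvariety of $\Sigma$ is divisible by $2^k$. In particular, $\Sigma$ contains no line.
\item We have $\dim\Sigma\le2$, the map $\nu:X\to D$ is birational, and $\deg D=12$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $\Sigma$, the map $\psi$ is the quotient map $B\to F_\varphi$ followed by the inclusion $F_\varphi\subset E$. Hence $\bw^3\varphi$ and $\bw^2\psi$ are nonzero proportional sections of $(\bw^3B)(-h)\simeq(\bw^2B^*)(h)$. So $\OO(3)\simeq\cL^2$ on $\Sigma_{\rm red}$. This proves the first assertion and (i). Since $8$ does not divide $12$, we have $D\not\subset\Sigma$, and (ii) follows.
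\end{proof}

\begin{lemma}\label{lem:avoid}
Let $T\subset\PP(U)$ be a point, a curve, a plane or a quadric surface. Then $C_p\cap T=\emptyset$ for general $p$.
\end{lemma}

\begin{proof}
For points and curves this follows from \eqref{eq:fibers}. So we may assume that $T$ is an irreducible surface contained in $D$. It contains lines, so $\dim(T\cap\Sigma)\le1$. The morphism $\pi\circ\nu^{-1}:T\setminus\Sigma\to S$ is not dominant, because $T$ is rational.
\end{proof}

By Lemma~\ref{lem:homs}, $E^*(-\xi)$ is a subbundle of $W^*\otimes\OO_X$. Its twist $E^*(-\xi-H)$ is killed by $\nu^*\rho$, because $\psi\varphi(a)=0$ on $X$ for all $\psi\in V$. So $\nu^*\rho$ factors through a map between two bundles of rank seven. Taking the determinant, we see that the scheme $\Delta=\nu^{-1}(\Sigma)$ is a Cartier divisor on $X$, and that
\begin{equation}\label{eq:Delta}
\Delta\sim7H-2\xi-h,\qquad H^2\Delta=32,\qquad\Delta\cdot X_p=60\quad\text{for general }p.
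\end{equation}

Let $\eta$ be the generic point of a two-dimensional component of $\Sigma$. The map $\nu$ is finite over $\eta$, and by \eqref{eq:fibers} the module $(\nu_*\OO_X)_\eta$ is generated by two elements. Hence
\begin{equation}\label{eq:lengths}
\length\bigl((\nu_*\OO_X)_\eta\otimes\OO_{\Sigma,\eta}\bigr)\le2\length(\OO_{\Sigma,\eta}).
\end{equation}
Multiplying by the degree of the component and summing over $\eta$, we obtain $32\le2\deg\Sigma$. Here $\deg\Sigma$ is the degree of the two-dimensional cycle of $\Sigma$.

\subsection{The cubic syzygy}

A section of $\cR(k+1)$ is in particular a linear map $\Psi:W\to\Sym^kU^*$. Outside $\Delta$, the kernel of $\nu^*\rho$ equals $E^*(-\xi-H)$. Since $X$ is integral, there is therefore a section $\sigma\in H^0(X,E^*(kH-\xi))$ such that
\begin{equation}\label{eq:sigma}
\Psi(\theta)(\varphi)=\sigma(\theta(a))\qquad\text{on }X,\text{ for all }\theta\in W.
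\end{equation}
In particular, the forms in $\Psi(\cK_p)$ vanish on $C_p$ for general $p$.

\begin{proposition}\label{prop:split}
We have $\cR\simeq\OO(-4)\oplus\OO(-5)$. The scheme $\Sigma$ is a Cohen--Macaulay surface of degree $16$, and equality holds in \eqref{eq:lengths} for every $\eta$.
\end{proposition}

\begin{proof}
The curve $C_p$ lies on no quadric, and the spaces $\cK_p$ span $W$. Hence $H^0(\cR(3))=0$.

The sheaf $\cR$ is reflexive of rank two. From \eqref{eq:RL} we get $c_1(\cR)=-9$ and $c_2(\cR)=36-\deg\Sigma$, so
\[
c_1(\cR(4))=-1,\qquad c_2(\cR(4))=16-\deg\Sigma\le0.
\]
By Bogomolov's inequality \cite[Theorem~7.3.1]{HL}, $\cR(4)$ is not semistable, so it has a nonzero section. This section has no divisorial zeros, because $H^0(\cR(3))=0$. It gives an exact sequence
\[
0\longrightarrow\OO\longrightarrow\cR(4)\longrightarrow I_Z(-1)\longrightarrow0
\]
with $\operatorname{codim}Z\ge2$, and $c_2(\cR(4))$ is the degree of the codimension two part of $Z$. Hence $\deg\Sigma=16$ and $\operatorname{codim}Z\ge3$. It follows that $\Ext^1(I_Z(-1),\OO)=H^1(\OO(1))=0$. So the sequence splits, and $Z$ is empty because $\cR$ is reflexive.

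Now \eqref{eq:RL} is a locally free resolution of $\cL$ of length two. Therefore $\cL$, and with it $\OO_\Sigma$, is Cohen--Macaulay of pure codimension two. The last assertion holds because $32=2\deg\Sigma$.
\end{proof}

\section{\texorpdfstring{The quartic curve $\Lambda$}{The quartic curve}}\label{sec:Lambda}

From now on $\Psi:W\to\Sym^3U^*$ denotes the nonzero section of $\cR(4)$, which is unique up to a scalar. We put $J=\Psi(W)$, and let $\Lambda\subset\PP(U)$ be the scheme cut out by $J$. Dualizing \eqref{eq:RL} gives an exact sequence
\begin{equation}\label{eq:dual}
0\longrightarrow V\otimes\OO(-4)\longrightarrow W\otimes\OO(-3)\xrightarrow{(\Psi,\,*)}\OO\oplus\OO(1)\longrightarrow\cL'\longrightarrow0,
\end{equation}
where $\cL'=\mathscr Ext^2(\cL,\OO(-4))$ is a Cohen--Macaulay $\OO_\Sigma$-module of dimension two. Thus
\begin{equation}\label{eq:OLambda}
\OO_\Lambda=\coker\bigl(\OO_\Sigma(1)\to\cL'\bigr).
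\end{equation}
In particular, $\Lambda\subset\Sigma$.

\subsection{Dimension and Hilbert polynomial}

\begin{lemma}\label{lem:nosurface}
The scheme $\Lambda$ has dimension at most one.
\end{lemma}

\begin{proof}
We first show that $\dim J\ge8$. The section $\sigma$ in \eqref{eq:sigma} is nonzero, since $D\not\subset\Lambda$. So if $\theta,\theta'$ are nonzero elements of $\ker\Psi$, then $\theta(a)\wedge\theta'(a)=0$ on $X$. This expression is quadratic in $a$, and the general $X_p$ is a reduced quintic, so it vanishes identically. As $\theta$ has generic rank two, $\theta'$ is the product of $\theta$ and a rational function. By Lemma~\ref{lem:maps}(i) this function is constant. Hence $\dim\ker\Psi\le1$.

Suppose that $\Lambda$ contains an integral surface $T$. Two general cubics of $J$ meet in a surface $Z$ of degree $9$ containing $T$. By Lemma~\ref{lem:M}, $T$ has degree $4$ or $8$ and contains no line.

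If $\deg T=8$, then $Z$ links $T$ to a plane $\Pi$, and $I_T/I_Z\simeq\omega_\Pi\otimes\omega_Z^{-1}=\OO_\Pi(-4)$. So $T$ lies on only two cubics, a contradiction.

If $\deg T=4$, then $T$ spans $\PP^4$, since the cubics of $J$ have no common factor. A general hyperplane section $\Gamma$ of $T$ is an integral quartic curve spanning $\PP^3$, of arithmetic genus $1$ or $0$. In the first case $\Gamma$ is a complete intersection of two quadrics. Then so is $T$, and $T$ contains a line. In the second case $\Gamma$ lies on a unique quadric, which is smooth, it has type $(1,3)$ there, and $h^0(I_{\Gamma/\PP^3}(3))=7$. Since $h^0(I_T(3))\ge8$, the surface $T$ lies on a quadric threefold. This threefold is not smooth, because $\Gamma$ does not have type $(2,2)$. So it is a cone over the smooth quadric surface, and the planes of one ruling meet $T$ in lines. Both cases are impossible.
\end{proof}

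\begin{proposition}\label{prop:Lambda}
\begin{enumerate}[(i)]
\item The scheme $\Lambda$ has Hilbert polynomial $4n+1$. It is abstractly isomorphic to a plane conic, possibly singular, in such a way that $M|_\Lambda$ is the hyperplane bundle. Moreover $\OO_\Lambda(H)\simeq M^2$ and $\cL|_\Lambda\simeq M^3$.
\item The map $\Psi$ is injective, and the space of linear syzygies of $J$ is $V\subset W\otimes U^*$. In particular, $J$ determines $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{lem:nosurface}, the map $\OO_\Sigma(1)\to\cL'$ is surjective at the generic points of $\Sigma$. Its source and target have the same length at these points, so it is bijective there. It is therefore injective, since $\Sigma$ is Cohen--Macaulay. By \eqref{eq:OLambda}, $\OO_\Lambda$ then has depth at least one at every closed point.

The resolution \eqref{eq:RL} gives
\[
\chi(\cL(n))=7\tbinom{n+4}4-9\tbinom{n+3}4+\tbinom n4+\tbinom{n-1}4=8n^2+10n+8.
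\]
The Euler characteristic of a line bundle depends only on its numerical class, and $\cL(n)\equiv M^{2n+3}$. Hence $\chi(M^k)=2k^2-7k+11$. Using Serre duality on $\PP^4$ for $\cL'$, we get
\[
\chi(\cL'(n))=\chi(\cL(-n-1))=8n^2+6n+6,\qquad\chi(\OO_\Sigma(n+1))=\chi(M^{2n+2})=8n^2+2n+5.
\]
So $\Lambda$ is a Cohen--Macaulay curve with Hilbert polynomial $4n+1$.

The reduced components of $\Lambda$ have even degree by Lemma~\ref{lem:M}. As $\chi(\OO_\Lambda)=1$, there are three possibilities: a smooth rational quartic, two smooth conics meeting in one reduced point, or a ribbon on a smooth conic with conormal bundle $\OO_{\PP^1}(-1)$. The ribbon is split, because $H^1(T_{\PP^1}(-1))=0$ \cite{BE}, so it is isomorphic to a planar double line. In all cases $H^1(\OO_\Lambda)=0$. Line bundles on $\Lambda$ are thus determined by their degrees on the components, and the remaining assertions follow from Lemma~\ref{lem:M}.

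(ii) Let $\mathcal G$ be the kernel of $\Psi:W\otimes\OO(-3)\to\OO$. By \eqref{eq:dual} and the injectivity just proved, there is an exact sequence
\[
0\longrightarrow V\otimes\OO(-4)\longrightarrow\mathcal G\longrightarrow I_\Sigma(1)\longrightarrow0.
\]
A quintic containing $\Sigma$ cannot contain $D$, so it would make $5H-\Delta$ effective. This class has degree $-10$ on the general fiber of $\pi$. Hence $H^0(I_\Sigma(5))=0$, which gives $H^0(\mathcal G(3))=0$ and $H^0(\mathcal G(4))=V$.
\end{proof}

Smoothness of $\Lambda$ for general $S$ will only be obtained in Section~\ref{sec:proof}. Until then we use the following facts, which hold for every conic:
\[
\omega_\Lambda\simeq M^{-1},\qquad H^1(\OO_\Lambda)=0,\qquad h^0(\Lambda,M^k)=\max(2k+1,0).
\]

\subsection{Nondegeneracy}

For general $p$ we put
\[
K_p=\Psi(\cK_p).
\]
This is a three-dimensional space of cubics containing $C_p\cup\Lambda$.

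\begin{proposition}\label{prop:span}
The curve $\Lambda$ spans $\PP(U)$. Hence $U^*\simeq H^0(\Lambda,M^2)$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda$ lies in a hyperplane $\PP^3$, and let $I$ be its ideal sheaf there. By its Hilbert polynomial, $\Lambda$ is not a plane curve. So $h^1(I(1))=1$, and a general plane section $Z$ of $\Lambda$ is a noncollinear scheme of length $4$, because $h^0(\OO_\Lambda)=1$. The ideal of $Z$ is then $3$-regular. It follows that $h^1(I(2))\le1$, and that from $n=2$ on the numbers $h^1(I(n))$ decrease strictly until they vanish \cite[Lecture~14]{Mum}. Hence
\[
h^0(I(4))=35-17=18.
\]

Since $h^0(\OO_\Lambda(2H))=9$, the curve $\Lambda$ lies on a quadric $\{q=0\}\subset\PP^3$. For general $p$, the scheme $\Gamma=C_p\cap\PP^3$ misses this quadric by Lemma~\ref{lem:avoid}, and in particular it is finite. By Lemma~\ref{lem:Cp}, $\Gamma$ lies on no quadric of $\PP^3$, and $K_p$ restricts injectively to $\PP^3$.

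The products of $K_p$ with linear forms span a space of quartics of dimension at least $9$. Indeed, we may pass to initial terms, and two distinct cubic monomials have at most one common multiple of degree four. These quartics vanish on $\Gamma\cup\Lambda$. The multiples of $q$ form a $10$-dimensional space of quartics vanishing on $\Lambda$, and no nonzero one vanishes on $\Gamma$. Hence $h^0(I(4))\ge19$, a contradiction.
\end{proof}

\section{Reconstruction from a single fiber}\label{sec:reconstruction}

\subsection{A net of skew forms}

For general $p$ the curves $C_p$ and $\Lambda$ are disjoint, by Lemma~\ref{lem:avoid}. For every $[\varphi]\in\Lambda$ the inclusion $F_\varphi\subset E$ is then an isomorphism at $p$. We obtain an exact sequence of bundles on $\Lambda$:
\begin{equation}\label{eq:taut}
0\longrightarrow\cS\xrightarrow{\ \varphi\ }B_p\otimes\OO_\Lambda\xrightarrow{\ \psi\ }\cQ\longrightarrow0,\qquad\cS=A_p\otimes M^{-2},\quad\cQ=E_p\otimes M^3.
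\end{equation}
It is the pullback under $\gamma_p$ of the tautological sequence of $\Gr(3,B_p)$.

By Lemma~\ref{lem:Cp}, the minors make $(\bw^3B^*)(h)$ a subbundle of $\Sym^3U^*\otimes\OO_S$ outside a finite set. So $\Psi$ induces a map on $S$,
\[
\kappa:\cK\longrightarrow(\bw^3B^*)(h)\simeq(\bw^2B)(-h).
\]
At a fixed point $p$ we trivialize all determinants, and regard $K_p$ as a subspace of $\bw^3B_p^*\simeq\bw^2B_p$. It consists of Pl\"ucker linear forms that vanish on $\gamma_p(\Lambda)$. Thus for $x\in\Lambda$, the image of $K_p$ in $\bw^2\cQ_x$ is zero. The differentials of these forms at $\gamma_p(x)$ are given by the induced map $K_p\to\cS_x\otimes\cQ_x$, whose kernel is $K_p\cap\bw^2\cS_x$.

\begin{lemma}\label{lem:transverse}
For general $p$, we have $K_p\cap\bw^2\cS_x=0$ for every $x\in\Lambda$.
\end{lemma}

\begin{proof}
Fix $x=[\varphi]\in\Lambda$ and let $p$ vary. Outside a finite subset of $S$, the sequence $0\to A\to B\to E\to0$ given by $\varphi$ and $\psi$ is exact. So $\kappa$ induces a map
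\[
\kappa_x:\cK\longrightarrow A\otimes E(-h),
\]
which extends to all of $S$. If $\kappa_x=0$, the cubics in $K_p$ are singular at $x$ for general $p$. By Lemma~\ref{lem:K}, all cubics in $J$ are then singular at $x$. This is impossible, because $J$ cuts out $\Lambda$ and $\dim T_x\Lambda\le2$.

So $\kappa_x\ne0$. The saturation of its image has rank at most $3$ and slope in $[-\frac13,-\frac16]$. It therefore has rank $3$ and slope $-\frac13$, and $\cK$ maps isomorphically onto it. Hence $\kappa_x$ is injective on the fibers outside a finite set. The pairs $(x,p)$ for which the assertion fails thus form a set of dimension at most one, which does not dominate $S$.
\end{proof}

Consider the rank seven bundle
\[
\cN=\ker\bigl(\bw^2B_p^*\otimes\OO_\Lambda\to\bw^2\cS^*\bigr)\simeq(\cQ^*\otimes B_p^*)/\Sym^2\cQ^*.
\]

\begin{lemma}\label{lem:N}
For general $p$, we have $H^0(\Lambda,\cN)=0$ and $h^0(\Lambda,\cN\otimes M^2)=11$.
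\end{lemma}

\begin{proof}
The bundle $\cN$ is an extension of $\cQ^*\otimes\cS^*\simeq(M^{-1})^{\oplus6}$ by $\bw^2\cQ^*\simeq M^{-6}$, so it has no sections. Also $\chi(\cN\otimes M^2)=10\cdot5-3\cdot13=11$. Suppose that $H^1(\cN\otimes M^2)\ne0$ for general $p$.

\emph{Step 1: the consequence at one point.} As $H^0(\cS)=0$, the map $\psi$ embeds $B_p$ into $E_p\otimes H^0(M^3)$. By Serre duality there is a nonzero map $\cN\to M^{-3}$. Such a map is a tensor $e_1\otimes b_2-e_2\otimes b_1\in E_p\otimes B_p$ with zero image in $\Sym^2E_p\otimes H^0(M^3)$, where $e_1,e_2$ is a basis of $E_p$. The condition means that $b_i=e_i\otimes f$ for some $f\in H^0(M^3)$. Thus nonzero maps $\lambda:\cN\to M^{-3}$ correspond to nonzero sections $f$ with $E_p\otimes f\subset B_p$.

For any such $f$, and any local section $\beta$ of $\cN$, we have $\beta(b_1,b_2)=f\lambda(\beta)$. Since $H^0(M^{-1})=0$, every global section $\beta$ of $\cN\otimes M^2$ satisfies $\beta(b_1,b_2)=0$. For $\omega\in K_p\subset\bw^3B_p^*$ and $a\in A_p$, the contraction $\omega(\varphi(a),\cdot,\cdot)$ is such a section. By Proposition~\ref{prop:span}, we get $\omega(\varphi(a),b_1,b_2)=0$ for all $\varphi\in U$. The vectors $\varphi(a)$ span $B_p$ as soon as $[a]\notin X_p$. In terms of $\bw^2B_p$, we have shown that
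\begin{equation}\label{eq:Kdeg}
K_p\subset(E_p\otimes f)\wedge B_p.
\end{equation}

\emph{Step 2: varying the point.} The subsheaf $B\subset E\otimes H^0(M^3)$ on $S$ is saturated, because a subsheaf of rank five has slope at most $\frac12$ and hence $c_1\le2h$. The condition $E_p\otimes f\subset B_p$ is linear in $f$, so it has a nonzero solution over the function field of $S$. This solution spans a saturated line subsheaf $\OO_S(-mh)\subset H^0(M^3)\otimes\OO_S$. We obtain a saturated subsheaf
\[
B_0=E(-mh)\subset B,
\]
and $m\ge1$ because $B$ is stable.

The bundle $B'=(B/B_0)^{**}$ has rank $3$ and slope $(2m+1)/3\le m$. Its subsheaves of rank two have slope at most $m$, because subsheaves of $B$ of rank four have $c_1\le h$. By \eqref{eq:Kdeg}, $\kappa$ induces a map $\cK\to B_0\otimes B'(-h)$, that is, a map
\[
\cK\otimes B_0^*(h)\longrightarrow B'.
\]
The source is semistable of slope $m+\frac16$, so this map has rank at most one.

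For general $p$, it follows that $K_p\subset\bw^2B_1$ for a three-dimensional subspace $B_1\subset B_p$, and hence $K_p=\bw^2B_1$. Let $x\in\Lambda$. The image of $\bw^2B_1$ in $\bw^2\cQ_x$ is zero, so $\dim(B_1\cap\cS_x)\ge2$. Then $K_p\cap\bw^2\cS_x\ne0$, contrary to Lemma~\ref{lem:transverse}.
\end{proof}

\subsection{Recovering the nine cubics}

Let $p$ be general, and write $C=C_p\simeq X_p$. The line bundle $\OO_C(-\xi)$ is the kernel of $A_p\otimes\OO_C\to B_p\otimes\OO_C(H)$. So the space
\[
\mathscr A=\bigl\{\alpha\in A_p\otimes H^0(I_\Lambda(3)):\alpha|_C\in H^0(\OO_C(3H-\xi))\bigr\}
\]
of $A_p$-valued cubic forms depends only on $t_p$ and $\Lambda$.

\begin{proposition}\label{prop:J}
For general $p$, we have $K_p=H^0(I_{C\cup\Lambda}(3))$, and $J$ is the span of the components of the elements of $\mathscr A$. In particular, $(t_p,\Lambda)$ determines $J$ and $\Sigma$.
\end{proposition}

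\begin{proof}
We first bound the dimension of $\mathscr A$. The curve $C\subset\PP^2\times\PP^4$ is a complete intersection of five divisors of bidegree $(1,1)$. The line bundles $\OO(-1-k,1-k)$ are acyclic for $0\le k\le5$, so $\OO_C(H-\xi)$ is acyclic by the Koszul complex. Hence $\OO_C(2H-\xi)$ is $0$-regular on $\PP^4$ and has exactly $10$ sections.

Identify $\bw^2A_p^*$ with $A_p$. For $\beta\in\bw^2B_p^*$, the pullback $\varphi^*\beta$ is an $A_p$-valued quadratic form in $\varphi$. On $C$ it takes values in $\ker\varphi$. This defines a map
\[
\bw^2B_p^*\longrightarrow H^0(\OO_C(2H-\xi)).
\]
It is injective, because $C$ lies on no quadric and $H^0(\Lambda,\cN)=0$. So it is bijective. By regularity, the map $\bw^2B_p^*\otimes U^*\to H^0(\OO_C(3H-\xi))$ is surjective.

The space $A_p\otimes H^0(I_C(3))$ is spanned by the forms
\[
a\otimes\varphi^*\omega=\varphi^*\bigl(\omega(\varphi(a),\cdot,\cdot)\bigr),\qquad a\in A_p,\quad\omega\in\bw^3B_p^*.
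\]
Therefore every $\alpha\in\mathscr A$ can be written as $\alpha(\varphi)=\varphi^*(\beta(\varphi))$ with $\beta\in\bw^2B_p^*\otimes U^*$. Under $U^*\simeq H^0(M^2)$, the vanishing of $\alpha$ on $\Lambda$ means that $\beta\in H^0(\cN\otimes M^2)$. Lemma~\ref{lem:N} gives $\dim\mathscr A\le11$.

Since $\mathscr A$ contains $A_p\otimes H^0(I_{C\cup\Lambda}(3))$, we get $H^0(I_{C\cup\Lambda}(3))=K_p$. The quotient $\mathscr A/(A_p\otimes K_p)$ has dimension at most two. So the components of the elements of $\mathscr A$ span a space $J'\supset K_p$ of dimension at most $3+2\cdot3=9$.

It remains to show that $J\subset J'$. Let $a_1,a_2,a_3$ be a basis of $A_p$, and let $e\in E_p$. By Lemma~\ref{lem:K} there are $\theta_i\in W$ with $\theta_i(a_j)=\delta_{ij}e$. By \eqref{eq:sigma}, the form $\sum a_i\otimes\Psi(\theta_i)$ takes the value $\sigma(e)a$ at $([a],[\varphi])\in X_p$, so it belongs to $\mathscr A$. As $e$ varies, the $\theta_i$ and $\cK_p$ span $W$. Hence $J\subset J'$, and equality holds because $\dim J=9$.
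\end{proof}

\subsection{Recovering the surface}

Let $\mathscr D$ be the space of forms of degree $12$ on $\PP(U)$ that lie in $I_\Sigma^2$ at every generic point of $\Sigma$.

\begin{proposition}\label{prop:D}
For general $p$, the equation of $D$ spans the space of forms in $\mathscr D$ that vanish on $C_p$. In particular, $(t_p,\Lambda)$ determines $D$.
\end{proposition}

\begin{proof}
Let $\eta$ be a generic point of $\Sigma$, and put $N=(\nu_*\OO_X)_\eta$. This is a Cohen--Macaulay module of dimension one over a regular local ring of dimension two. It has two generators, so it is presented by a $2\times2$ matrix. The determinant is a local equation of $D$, because $\nu$ is birational. Equality in \eqref{eq:lengths} means that $N/I_\Sigma N$ is free of rank two over $\OO_{\Sigma,\eta}$, so the entries of the matrix lie in $I_\Sigma$. Thus the equation of $D$ belongs to $\mathscr D$.

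The curves $C_p$ cover $D$, so it now suffices to prove that $\dim\mathscr D\le2$. Let $G_1,G_2\in\mathscr D$ be forms that do not vanish on $D$. We must show that $G_1/G_2$ is constant on $X$.

The divisor of $\nu^*G_i$ contains $2\Delta$ along every component of $\Delta$ that is not contracted by $\nu$. The contracted components do not dominate $S$. On the generic fiber of $\pi$, which is an integral plane quintic, both $12H$ and $2\Delta$ have degree $120$. So $G_1/G_2$ is a regular function on this fiber, that is, $G_1/G_2\in\CC(S)$.

Suppose that this function is not constant. For general $c\in\CC$, let $\Gamma\in|mh|$, with $m\ge1$, be the divisor of zeros of $G_1/G_2+c$ on $S$. Consider the cycle
\[
\operatorname{div}\nu^*(G_1+cG_2)-2\Delta-\pi^*\Gamma.
\]
Since $c$ is general, it can have negative coefficients only along surfaces that are fibers of $\pi$ or are contracted by $\nu$. By \eqref{eq:fibers}, the class $hH$ has degree zero on all such surfaces. As $h$ and $H$ are nef, \eqref{eq:numbers} and \eqref{eq:Delta} give
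\[
0\le(12H-2\Delta-mh)\,hH=1968-2\cdot656-820m=656-820m.
\]
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:finite}
\begin{enumerate}[(i)]
\item The map $p\mapsto[C_p]$ is birational from $S$ onto a surface in the Hilbert scheme of $\PP(U)$.
\item The stabilizer of $D$ in $\PGL(U)$ is finite.
\item Only countably many polarized K3 surfaces admit a dominant rational map from $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For general $p$, a general point of $C_p$ is outside $\Sigma$, so it lies on no other $C_q$.

(ii) Suppose that a subgroup $T\subset\PGL(U)$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$ preserves $D$. Since $S$ is not uniruled, the map $D\dashrightarrow S$ contracts the general $T$-orbit. So $T$ preserves the general $C_p$, and has a fixed point on it. The fixed locus of $T$ is a finite union of linear subspaces, and by Lemma~\ref{lem:avoid} one of them must be a hyperplane. The closures of the nontrivial orbits are then lines through a common point. The general $C_p$ lies in no hyperplane, so it contains one of these lines and passes through that point. This contradicts \eqref{eq:fibers}.

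(iii) Let $\widetilde D$ be a resolution of $D$. A dominant map $\widetilde D\dashrightarrow S'$ embeds the transcendental Hodge structure $T(S')_\QQ$ into $H^2(\widetilde D,\QQ)$. Choose a marking of $S'$. The period of $S'$ is then determined by a subspace of the rational K3 lattice and a linear embedding of that subspace into $H^2(\widetilde D,\QQ)$. There are countably many such data, and we conclude by the Torelli theorem.
\end{proof}

\section{Rational curves of degree 12 and unirationality}\label{sec:proof}

\subsection{Rational curves on the quintic del Pezzo threefold}

Fix vector spaces $\sA,\sB,\sU$ of dimensions $3,5,5$. The group $\PGL(\sB)$ has an open orbit in $\Gr(3,\bw^2\sB)$. For a net $K$ in this orbit, the corresponding linear section of $\Gr(3,\sB)$ is $Y$, and the stabilizer of $K$ is $\operatorname{Aut}(Y)=\PGL_2$ \cite{MU,PV}. We view $K$ as a net of skew forms on $\sB^*$. Its nonzero elements have rank four, since forms of rank two have codimension three. A three-dimensional subspace of $\sB$ belongs to $Y$ exactly when its annihilator is isotropic for $K$.

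Spaces of rational curves on $Y$ were studied by Takagi and Zucconi \cite{TZ}, and their unirationality was proved by Fanelli, Gruson and Perrin \cite{FGP}. We include a short proof of the statement we need.

\begin{proposition}\label{prop:curves}
The space $\mathfrak R$ is irreducible and unirational.
\end{proposition}

\begin{proof}
For $0\ne u\in\sB^*$, the space $Ku=\{\omega(u,\cdot):\omega\in K\}\subset\sB$ has dimension at least two. Otherwise a pencil in $K$ would descend to the four-dimensional space $\sB^*/\CC u$, and would contain a form of rank two. It follows that the morphism $\PP(K)\to\PP(\sB^*)$, $\omega\mapsto\ker\omega$, is injective. It is given by quadrics, so its image contains no line. If $[u]$ is outside this image, then $\dim Ku=3$, and $Ku$ is the unique point of $Y$ whose annihilator contains $u$.

Let $\mathfrak Z$ be the space of triples $(\delta,\omega,u)$, where $\delta\subset\PP^1$ is an effective divisor of degree $6$, $\omega:\delta\to\PP(K)$ is a morphism, and $u\in\sB^*\otimes H^0(\OO_{\PP^1}(6))$ satisfies $\omega(u|_\delta,\cdot)=0$. The pairs $(\delta,\omega)$ form an open subset of the Hilbert scheme of six points on $\PP^1\times\PP^2$. This subset consists of curvilinear schemes, so it is irreducible and birational to $\Sym^6(\PP^1\times\PP^2)$. The conditions on $u$ are linear, of constant rank $24$. Hence $\mathfrak Z$ is a vector bundle of rank $11$ over an irreducible unirational variety.

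Let $\omega_1,\omega_2,\omega_3$ be a basis of $K$. The form $\omega_1(u,\cdot)\wedge\omega_2(u,\cdot)\wedge\omega_3(u,\cdot)$ has degree $18$ and vanishes on $\delta$. Divide it by the equation of $\delta$. On the open subset $\mathfrak Z^\circ\subset\mathfrak Z$ where the quotient has no zero, we obtain a morphism $\PP^1\to Y$ of degree $12$.

We claim that every element of $\mathfrak R$ arises in this way. Let $\cS\simeq\OO(-4)^{\oplus3}$ and $\cQ\simeq\OO(6)^{\oplus2}$ be its tautological bundles, and let $u$ be a general section of $\cQ^*(6)\simeq\OO^{\oplus2}$. It has no zeros. By the first paragraph, the map $K\otimes\OO(-6)\to\cS$ defined by $u$ has generic rank three and has rank at least two everywhere. Its determinant vanishes on a divisor $\delta$ of degree $6$. Along $\delta$ its kernel is a line subbundle, which defines $\omega:\delta\to\PP(K)$. This proves the claim.

Since $\mathfrak R$ is open in the space of morphisms, it is the image of an open subset of $\mathfrak Z^\circ$. (It is nonempty; this also follows from the proof of Theorem~\ref{thm:main} below.)
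\end{proof}

\subsection{The parameter space}

Let $\mathfrak H$ be the $21$-dimensional component of the Hilbert scheme of $\PP(\sU)$ whose general point is a rational normal quartic. It contains every conic embedded by the complete linear system of twice its hyperplane class, since such a curve is a hyperplane section of the Veronese surface. Consider the triples
\[
(t,\Lambda,K)\in\bigl(\sU^*\otimes\Hom(\sA,\sB)\bigr)\times\mathfrak H\times\Gr(3,\bw^2\sB)
\]
such that $H^1(\OO_\Lambda(3))=0$ and $t(x)$ is injective for all $x\in\Lambda$. Through the minors of $t$, the net $K$ gives three cubics on $\PP(\sU)$. Let $\mathfrak P$ be the subscheme where these cubics vanish on $\Lambda$. It is the zero scheme of a section of a vector bundle of rank $3\cdot13=39$. The $59$-dimensional group
\[
\mathbf G=\GL(\sA)\times\GL(\sB)\times\GL(\sU)
\]
acts on $\mathfrak P$. For $S$ of Picard rank one and general $p\in S$, the triple $(t_p,\Lambda,K_p)$ defines a $\mathbf G$-orbit $O(S,p)\subset\mathfrak P$.

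\begin{lemma}\label{lem:smooth}
The orbit $O(S,p)$ has dimension $57$. Every irreducible component of $\mathfrak P$ that contains it has dimension $78$ and dominates $\mathfrak H\times\Gr(3,\bw^2\sB)$.
\end{lemma}

\begin{proof}
The image in $\PGL(U)$ of the stabilizer of $(t_p,\Lambda,K_p)$ preserves $D$, by Proposition~\ref{prop:D}. So it is finite, by Lemma~\ref{lem:finite}(ii). An automorphism of the Kronecker representation $t_p$ fixes every point of the reduced quintic $X_p\subset\PP(A_p)$. It is therefore a scalar on $A_p$, and the same scalar on $B_p$, which is spanned by the vectors $\varphi(a)$. Hence the stabilizer has dimension two.

For the second assertion we show that the $39$ equations have independent differentials in the direction of $t$. The projection $\mathfrak P\to\mathfrak H\times\Gr(3,\bw^2\sB)$ is then smooth at our point, of relative dimension $75-39=36$, over an irreducible base of dimension $42$.

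By Proposition~\ref{prop:span}, the differential is the composition
\[
U^*\otimes\Hom(A_p,B_p)=H^0(\cS^*\otimes B_p)\longrightarrow H^0(\cS^*\otimes\cQ)\longrightarrow K_p^*\otimes H^0(M^6).
\]
The first map is surjective because $\cS^*\otimes\cS$ is trivial and $H^1(\OO_\Lambda)=0$. The second comes from a map of bundles $(M^5)^{\oplus6}\to(M^6)^{\oplus3}$, which is surjective by Lemma~\ref{lem:transverse}. Its kernel is $\cT\otimes M^5$, where $\cT\subset\OO_\Lambda^{\oplus6}$ is a subbundle of rank three with determinant $M^{-3}$. The bundle $\cT\otimes M^5\simeq\bw^2\cT^*\otimes M^2$ is globally generated, so its $H^1$ vanishes. Hence the second map is surjective too.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bundles $A,B,E$ are rigid and stable, so they exist in families \'etale locally over a dense open subset of $\MM_{42}$. The construction of $(t_p,\Lambda,K_p)$ and $D$, the conclusions of Propositions~\ref{prop:Lambda}, \ref{prop:J} and~\ref{prop:D}, and those of Lemmas~\ref{lem:M}(ii), \ref{lem:finite}(i)--(ii) and~\ref{lem:smooth} are constructible conditions on $(S,p)$. They hold on a Zariski dense set, hence on a dense open subset $\mathfrak U\subset\MM_{42,1}$.

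\emph{Step 1: the orbit determines the pointed surface.} Fix $S$ of Picard rank one. Consider all polarized surfaces $S'$ occurring in $\mathfrak U$, together with an isomorphism $\PP(U')\simeq\PP(U)$ that takes $D'$ to $D$. By Lemma~\ref{lem:finite}(ii) and (iii), there are countably many such pairs. Each gives a birational map $q'\mapsto[C'_{q'}]$ from $S'$ onto a surface $Z'$ in the Hilbert scheme of $\PP(U)$. Let $Z$ be the surface obtained from $S$ itself.

Let $p\in S$ be very general. Then $[C_p]$ lies on none of the surfaces $Z'\ne Z$. For each pair with $Z'=Z$, it lies in the open set over which the birational map $S'\dashrightarrow Z$ is an isomorphism.

Suppose that $(S',p')\in\mathfrak U$ and $O(S',p')=O(S,p)$. By Proposition~\ref{prop:D}, there is an isomorphism $\PP(U')\simeq\PP(U)$ taking $C'_{p'}$ to $C_p$ and $D'$ to $D$. By the choice of $p$, we have $Z'=Z$, and the resulting birational map $S'\dashrightarrow S$ sends $p'$ to $p$. It is an isomorphism, because both surfaces are K3, and it respects the polarizations, because $\Pic(S)=\ZZ h$. So $(S',p')\simeq(S,p)$.

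The points of $\mathfrak U$ that are determined by their orbit thus form a dense constructible set. After shrinking $\mathfrak U$, distinct points have distinct orbits.

\emph{Step 2: dominance.} By Step~1, the union of the orbits $O(S,p)$ over $\mathfrak U$ is an irreducible constructible subset of $\mathfrak P$ of dimension $21+57=78$. By Lemma~\ref{lem:smooth}, it is dense in a component $\mathfrak P_0$ of $\mathfrak P$ that dominates $\mathfrak H\times\Gr(3,\bw^2\sB)$. So for general $(S,p)$, the curve $\Lambda$ is a rational normal quartic and $K_p$ lies in the open orbit. Together with Proposition~\ref{prop:J}, this proves (i) and (ii).

Let $\mathfrak P^\circ\subset\mathfrak P$ be the open subset where $\Lambda$ is a rational normal quartic, $K$ lies in the open orbit, and $\coker(t|_\Lambda)\simeq\OO_{\PP^1}(6)^{\oplus2}$. By \eqref{eq:taut}, it meets $\mathfrak P_0$. The group $\mathbf G$ acts transitively on the pairs $(\Lambda,K)$ that occur. For a fixed pair and a fixed isomorphism $\Lambda\simeq\PP^1$, to give $t$ is to give an element of $\mathfrak R$ together with an isomorphism $\cS\simeq\sA\otimes\OO(-4)$. So $\mathfrak P^\circ$ is irreducible by Proposition~\ref{prop:curves}, and it is dense in $\mathfrak P_0$. Moreover, the $\mathbf G$-orbits in $\mathfrak P^\circ$ correspond bijectively to the $(\PGL_2\times\PGL_2)$-orbits in $\mathfrak R$.

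The map in (iii) is therefore dominant, and it is generically injective by Step~1. In characteristic zero it is birational.
\end{proof}

\begin{corollary}\label{cor:unirational}
The universal K3 surface $\MM_{42,1}$ and the moduli space $\MM_{42}$ are unirational.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(iii) both are dominated by $\mathfrak R$, which is unirational by Proposition~\ref{prop:curves}.
\end{proof}

Consider the universal family over the open subset of $\MM_g$ where the polarized surfaces have no nontrivial automorphism. O'Grady's generalized Franchetta conjecture \cite[Section~5]{OG} asserts that every class in $\mathrm{CH}^2$ of this family restricts, on each fiber, to a multiple of the Beauville--Voisin class \cite{BV}.

\begin{corollary}\label{cor:franchetta}
The generalized Franchetta conjecture is true in genus $42$.
\end{corollary}

\begin{proof}
Lu \cite[Theorem~1.2]{Lu} proved the conjecture for every $g\ge3$ such that $\MM_{g,1}$ is rationally connected. Corollary~\ref{cor:unirational} gives this hypothesis for $g=42$.
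\end{proof}

\begin{remark}\label{rem:sharp}
The moduli space $\MM_{42,2}$ of two-pointed surfaces is not uniruled. The vector $\frac12(1,1,1,3,3,3,3,17)$ of the lattice $E_8$ is primitive and has norm $82$. The roots orthogonal to it form a system of type $A_2+A_3$, with $18$ elements. The associated quasi-pullback of the Borcherds form is therefore a cusp form of weight $12+9=21$ with character $\det$ \cite{GHS}. By Ma's theorem \cite{Ma}, a cusp form of weight $19+n$ with this character gives a canonical form on a smooth projective model of $\MM_{g,n}$. Together with Corollary~\ref{cor:unirational}, this shows that $\MM_{42,n}$ is unirational exactly for $n\le1$.
\end{remark}

\end{document}
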